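\documentclass[a4paper,reqno,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}

\begin{document}
\title{Ryser's conjecture for large transitive Latin squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ryser conjectured that every Latin square of odd order has a transversal. Equivalently, for odd $n$, any $n$ perfect matchings that decompose $K_{n,n}$ should have a rainbow matching of size $n$. We prove this for all sufficiently large Latin squares whose autotopy group is transitive on the rows, on the columns and on the symbols. If the group is transitive on the cells, we also determine exactly which large squares of even order have a transversal. For large orders, this extends the Hall--Paige theorem from groups to G-loops.
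\end{abstract}

\section{Introduction}

This paper deals with the question of when $n$ matchings of size exactly $n$ have a rainbow matching of size $n$, that is, a matching with one edge from each of them.

The question comes from Latin squares. A \emph{Latin square} of order $n$ is an $n\times n$ array on $n$ symbols in which no row or column repeats a symbol. A \emph{transversal} is a set of $n$ cells no two of which share a row, a column or a symbol. The symbols decompose $K_{n,n}$ into $n$ perfect matchings, and the transversals are their rainbow matchings of size $n$. The addition table of $\Z_n$ has no transversal if $n$ is even. Ryser~\cite{ryser} conjectured that there are no such examples of odd order.

\begin{conjecture}\label{conj:ryser}
Every Latin square of odd order has a transversal.
\end{conjecture}

Much is known if some slack is allowed. Aharoni and Berger~\cite{ab} conjectured that any $n$ matchings of size $n+1$ in a bipartite multigraph have a rainbow matching of size $n$. Clemens and Ehrenm\"uller~\cite{ce} showed that size $(3/2+o(1))n$ suffices, and Pokrovskiy~\cite{pok} lowered this to $(1+o(1))n$; see also~\cite{mps}. For Latin squares, following work of Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{kpsy}, Montgomery~\cite{mont} found a rainbow matching of size $n-1$ whenever $n$ is large.

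The last edge is subject to arithmetic obstructions, and full transversals are known only for special classes. These include random Latin squares~\cite{kwan}, quasirandom Latin squares~\cite{emmq} and tables of groups. For groups the answer was conjectured by Hall and Paige~\cite{hp} and proved by Wilcox, Evans and Bray~\cite{wilcox,evans,bray}, using the classification of finite simple groups. Other proofs for large groups were given in~\cite{emm,mp}. Pula~\cite{pula} proposed to look for analogues of this theorem for non-associative loops.

Here we assume only symmetry. An \emph{autotopism} of a Latin square is a triple of permutations, of the rows, the columns and the symbols, which maps the square to itself. We call the square \emph{transitive} if its group of autotopisms is transitive on each of these three sets. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that every transitive Latin square of odd order $n\ge n_0$ has a transversal.
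\end{theorem}

In a group of odd order the main diagonal is a transversal, but in other transitive squares the transversals can be severely restricted. For odd $q$, Luria~\cite{luria} considered the operation
\[
(i,a)\circ(j,b)=(i+j,\ a+b+\one_{i=j=0})
\]
on $\Z_3\times\Z_q$. He showed that every transversal lies inside the three blocks with $i=j$ or avoids them completely. If $3\nmid q$, then a relabelling replaces $\one_{i=j=0}$ with $3^{-1}\one_{i=j}$, so this square is transitive. Squares of this kind form the extremal case of our proof.

Call a Latin square of order $n$ \emph{obstructed} if there is some $k\ge1$, with $n/2^k$ an odd integer, for which the following holds. The rows, the columns and the symbols can each be labelled with the elements of $\Z_{2^k}$, using every label equally often, so that the three labels of every cell sum to $0$. All $3n$ labels then sum to $2^{k-1}\ne0$, so there is no transversal. If there is more symmetry, this classical obstruction is the only one.

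\begin{theorem}\label{thm:even}
There is an integer $n_0$ such that a Latin square of order $n\ge n_0$ whose autotopisms act transitively on the cells has a transversal if and only if it is not obstructed.
\end{theorem}

These squares are the tables of G-loops, the loops that are isomorphic to all their loop isotopes. They include all groups. We stress that both theorems need their symmetry assumption: we settle neither Conjecture~\ref{conj:ryser} in general nor the conjecture of Aharoni and Berger.

We use the following notation. A Latin square of order $n$ is identified with the $3$-uniform hypergraph $H=(V,E)$ whose parts $V_1,V_2,V_3$ are the rows, columns and symbols, and whose edges are the cells. Thus any two vertices from different parts lie in exactly one cell, and transversals are perfect matchings. For a function $f$ and a subset $U$ of its domain we write $f(U)=\sum_{w\in U}f(w)$. For $\psi\colon E\to\R$ we put $\partial\psi(w)=\sum_{e\ni w}\psi(e)$. A \emph{fractional perfect matching} is a function $p\ge0$ on the edges with $\partial p=1$, and we write $\langle p,v\rangle=\sum_ep(e)v(e)$. Let $\T=\R/\Z$, let $\|s\|$ be the distance from $s$ to the nearest integer, and let $\ee(s)=\exp(2\pi is)$. All implicit constants are absolute, and $\tO$ hides a fixed power of $\log n$. Rounding is ignored where it does not matter.

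\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:even}}

The idea of the proof is as follows. Every labelling $\chi\colon V\to\T$ whose sum on each cell is close to $0$ restricts the vertex sets that a small matching can cover. We first build an absorber for which these are the only restrictions (Claims~\ref{cl:star}--\ref{cl:absorber}). Next we find almost perfect matchings on which one given function has a prescribed sum (Claims~\ref{cl:frac} and~\ref{cl:nibble}). One function is enough, because the errors of all relevant labellings are essentially proportional (Claims~\ref{cl:rank} and~\ref{cl:criterion}). For odd $n$ we finally show that the required sum can be attained, unless the square has three disjoint subsquares of order $n/3$, to each of which the argument does apply (Claims~\ref{cl:structure}--\ref{cl:critical}).

Several ingredients are borrowed. Absorbers made of exchangeable pairs of vertices and robustly matchable graphs appear in~\cite{mont,mp}. Turning a signed solution into a genuine one is an idea from design theory, see~\cite{keevash}. Summing labels over a transversal is the usual Delta lemma argument, see~\cite{wanless}. The count of closed walks in Claim~\ref{cl:star} is a weighted form of an argument of Janzer~\cite{janzer}. We also need the following three results. The first is stated in~\cite{trees} for large $q$; for bounded $q$ a complete bipartite graph will do. The third is the case $r=3$, $\delta=1/2$ of~\cite[Theorem~1.2]{egj}.

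\begin{theorem}[Montgomery~\cite{trees}]\label{thm:template}
For every $q\ge1$ there is a bipartite graph with maximum degree $O(1)$ and classes $Y_0$ and $Y_1\cup Y_2$, where $|Y_0|=3q$ and $|Y_1|=|Y_2|=2q$, which has a perfect matching between $Y_0$ and $Y_1\cup Y'$ for every $Y'\subseteq Y_2$ of size $q$.
\end{theorem}

\begin{theorem}[H\aa stad~\cite{hastad}]\label{thm:transfer}
For every lattice $\cL$ of full rank in $\R^r$ and every $z\in\R^r$ there is a non-zero vector $\xi$ in the dual lattice such that $\operatorname{dist}(z,\cL)\le(6r^2+1)\|\langle\xi,z\rangle\|/\|\xi\|_2$.
\end{theorem}

\begin{theorem}[Ehard, Glock and Joos~\cite{egj}]\label{thm:egj}
Let $\Delta$ be large, and let $G$ be a $3$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$ and at most $\exp(\Delta^{1/900^2})$ edges. Let $\omega_1,\omega_2\ge0$ be functions on $E(G)$ with $\omega_i(E(G))\ge\Delta^{3/2}\max\omega_i$. Then $G$ has a matching $M$ with $\omega_i(M)=(1\pm\Delta^{-1/900})\,\omega_i(E(G))/\Delta$ for $i=1,2$.
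\end{theorem}

From now on let $\eps=10^{-5}$, let $n$ be sufficiently large, and let $H$ be a transitive Latin square of order $n$.

\medskip\noindent\textbf{The absorber.}
A \emph{star} with \emph{centre} $e=\{w_1,w_2,w_3\}\in E$, where $w_i\in V_i$, is a triple $S=(f_1,f_2,f_3)$ of cells with $w_i\in f_i$. It is \emph{proper} if these three cells are disjoint, and in that case $P(S)$ denotes their six vertices outside $e$. Of the $n^3$ stars with a given centre, only $O(n^2)$ are not proper.

Call a proper star $S$ \emph{good} if for every $Z\subseteq V$ with $|Z|\le n^{1-\eps/2}$ there is a set $I\subseteq V\setminus(Z\cup P(S))$ with $|I|\le12\lceil\log n\rceil$ such that both $H[I]$ and $H[I\cup P(S)]$ have perfect matchings.

\begin{claim}\label{cl:star}
For every cell $e$, all but at most $n^3/\log n$ stars with centre $e$ are good.
\end{claim}

\begin{proof}
Suppose that this fails for $e$. Then it fails for every cell in the orbit $\Omega$ of $e$. Hence at least $|\Omega|n^3/(2\log n)$ proper stars $S$ with centre in $\Omega$ are not good. For each of them fix a set $Z(S)$ which shows this. By transitivity, every vertex lies in exactly $|\Omega|/n$ cells of $\Omega$.

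Regard these stars as the edges of a bipartite multigraph whose two classes of \emph{nodes} are copies of $V_1\times V_2\times V_3$. The star $(f_1,f_2,f_3)$ joins
\[
(f_3\cap V_1,\ f_1\cap V_2,\ f_2\cap V_3)\qquad\text{to}\qquad(f_2\cap V_1,\ f_3\cap V_2,\ f_1\cap V_3).
\]
A star is determined by one end and its centre. Moreover, one end and one vertex of the other end determine a cell $f_i$, and so a vertex of the centre. Thus, at a given node, at most $2|\Omega|/n$ edges have a given vertex in their centre or in their other end. Pass to a subgraph in which all degrees $d(a)$ are at least $|\Omega|/(4\log n)$. For every node and every $Y\subseteq V$, the proportion of its edges whose centre or other end meets $Y$ is now at most $8|Y|\log n/n$.

Give each edge $ab$ the weight $(d(a)d(b))^{-1/2}$, and each walk the product of the weights of its edges. Let $Q$ be the weighted adjacency matrix, let $k=\lceil\log n\rceil$, and put $c_j=\operatorname{tr}Q^{2j}$. Since $1$ is an eigenvalue of $Q$, we have $c_k\ge1$. H\"older's inequality for the eigenvalues gives
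\[
c_{k-1}\le(2n^3)^{1/k}c_k^{1-1/k}\le30c_k.
\]
For a walk of length $k$, let $Y$ be the set of all vertices that lie in one of its stars $S$ or in one of the corresponding sets $Z(S)$. Then $8|Y|\log n/n\le\beta:=n^{-\eps/3}$. Call a closed walk $a_0a_1\dots a_{2k}$ \emph{faulty} if $a_0$ or the centre of its first edge meets the set $Y$ of the subwalk $a_1\dots a_{k+1}$.

For an edge $s$ directed from $a_0$ to $a_1$ and a node $b$, let $F(s,b)$ be the total weight of those walks of length $k$ from $a_1$ to $b$ whose set $Y$ meets $a_0$ or the centre of $s$. Then $F(s,b)\le Q^k(a_1,b)$, and the sum of $F(s,b)$ over all $s$ ending in $a_1$ is at most $\beta d(a_1)Q^k(a_1,b)$. By the Cauchy--Schwarz inequality, the faulty closed walks have total weight
\[
\sum_{s,b}\frac{F(s,b)\,Q^{k-1}(b,a_0)}{\sqrt{d(a_1)d(a_0)}}
\le\Big(\sum_{s,b}\frac{F(s,b)^2}{d(a_1)}\Big)^{1/2}\Big(\sum_{s,b}\frac{Q^{k-1}(b,a_0)^2}{d(a_0)}\Big)^{1/2}
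\le(\beta c_kc_{k-1})^{1/2}<\frac{c_k}{4k}.
\]
So there is a closed walk, with stars $S_1,\dots,S_{2k}$, none of whose $4k$ rotations and reflections is faulty. As the stars are proper, its $2k$ nodes and $2k$ centres are pairwise disjoint triples. Let $I$ be the union of these triples, except for the centre and the two ends of $S_1$. Then $I$ is disjoint from $Z(S_1)\cup P(S_1)$.

The cells of $S_3,S_5,\dots,S_{2k-1}$ and the centres of $S_2,S_4,\dots,S_{2k}$ form a perfect matching of $H[I]$. The cells of $S_2,S_4,\dots,S_{2k}$ and the centres of $S_3,S_5,\dots,S_{2k-1}$ form one of $H[I\cup P(S_1)]$. This contradicts the choice of $Z(S_1)$.
\end{proof}

Let $t$ be an integer with $n^{1-10\eps}\le t\le n^{1-\eps}$, to be specified later. Fix a set $X$ with $t$ vertices in each part such that every vertex of $H$ lies in at least $t^2/(2n)$ cells whose other two vertices are in $X$. A random set has this property, by the Chernoff bound for the hypergeometric distribution. For $\chi\colon V\to\T$ put $|\chi|=\max_{e\in E}\|\chi(e)\|$. We call a set $W\subseteq X$ \emph{admissible} if
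\begin{equation}\label{eq:adm}
\|\chi(W)\|\le20t\,|\chi|\qquad\text{for every }\chi\colon V\to\T.
\end{equation}

\begin{claim}\label{cl:signed}
There is a function $m\colon E\to\Z_{\ge0}$ with $m(E)=\tO(t)$ such that for every admissible $W$ some $\psi\colon E\to\Z$ satisfies $\partial\psi=\one_W$ and $|\psi(e)|\le m(e)$ for all $e$.
\end{claim}

\begin{proof}
We first find a set $B$ of $O(\log n)$ vertices and functions $\psi_w\colon E\to\Z$ for $w\in V$, with $\|\psi_w\|_1=O(\log n)$, such that
\[
\rho(w):=\one_w-\partial\psi_w
\]
is supported on $B$. Two rows $x,x'$ define a permutation $z\mapsto z'$ of the symbols, where $e=\{x,y,z\}$ and $e'=\{x',y,z'\}$ are cells in the same column. Here $\one_{z'}=\one_z+\one_x-\one_{x'}+\partial(\one_{e'}-\one_e)$. If $x,x'$ are random, then the preimage of any given symbol is uniformly distributed. So by adding to a set of symbols its image under a suitable such permutation, we can reduce the density $\alpha$ of its complement to at most $\alpha^2$. Starting from one symbol, we reach all symbols in $\lceil2\log_2n\rceil$ steps. Put this symbol and the rows used into $B$. This defines $\psi_w$ for all symbols $w$. Finally add one row and one column to $B$. Every row and every column forms a cell with one of these two vertices and some symbol, which defines the remaining $\psi_w$.

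For a cell $e$ we have $\rho(e)=\partial\psi_e$, where $\psi_e:=\one_e-\sum_{w\in e}\psi_w$. Choose a maximal set of cells $b_1,\dots,b_r$ such that the vectors $\rho(b_i)\in\Z^B$ have distinct subset sums. Then $2^r\le(1+O(r\log n))^{|B|}$, and so $r=O(\log^2n)$. By maximality, every $\rho(e)$ is a combination of the $\rho(b_i)$ with coefficients in $\{-1,0,1\}$.

Let $W$ be admissible. For a homomorphism $\eta\colon\Z^B\to\T$, applying~\eqref{eq:adm} to $\chi=\eta\circ\rho$ gives
\begin{equation}\label{eq:dual}
\|\eta(\rho(W))\|\le20t\sum_{i=1}^r\|\eta(\rho(b_i))\|.
\end{equation}
In particular, every $\eta$ that vanishes on all $\rho(b_i)$ vanishes on $\rho(W)$. Hence $\rho(W)=\sum_iz_i\rho(b_i)$ for some $z\in\Z^r$. We may change $z$ by any vector of the lattice $\cL=\{y\in\Z^r:\sum_iy_i\rho(b_i)=0\}$.

If $\xi\in\R^r$ satisfies $\langle\xi,\cL\rangle\subseteq\Z$, then $\rho(b_i)\mapsto\xi_i$ extends to a homomorphism $\Z^B\to\T$, since $\T$ is divisible. So~\eqref{eq:dual} gives $\|\langle\xi,z\rangle\|\le20t\sqrt r\,\|\xi\|_2$. Taking $\xi$ very short and orthogonal to $\cL$, we see that $z$ is within distance $20t\sqrt r$ of the span of $\cL$. By Theorem~\ref{thm:transfer}, applied inside this span, the projection of $z$ is within distance $\tO(t)$ of $\cL$. We may therefore assume that $\|z\|_\infty\le t'$, where $t'=\tO(t)$ is an integer independent of $W$. Now take
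\[
\psi=\sum_{w\in W}\psi_w+\sum_iz_i\psi_{b_i}\qquad\text{and}\qquad m(e)=\sum_{w\in X}|\psi_w(e)|+t'\sum_i|\psi_{b_i}(e)|.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:absorber}
There is a set $A\subseteq V\setminus X$ of size $\tO(t)$ such that $H[A\cup W]$ has a perfect matching for every admissible $W$.
\end{claim}

\begin{proof}
We build an auxiliary $3$-uniform hypergraph $\cT$. Each of its vertices has a \emph{type} in $V$, and the three types in each of its edges form a cell. For every cell $e$ take $2m(e)$ new disjoint edges with types $e$, and call their vertices \emph{ports}. For every $w\in X$ add one further port $s_w$ of type $w$. With $q(w)=\partial m(w)+\one_X(w)$, there are $2q(w)-\one_X(w)$ ports of type $w$.

For every $w$ with $q(w)>0$ take a copy of the graph from Theorem~\ref{thm:template} with $q=q(w)$. Identify $Y_2$ with the set of ports of type $w$, after deleting one vertex of $Y_2$ if $w\in X$. Let $Y_1$ consist of new vertices of type $w$. Replace each vertex of $Y_0$ with a pair of new vertices whose types form a cell with $w$. The edges of the graph thereby become edges of $\cT$. For any $q(w)$ ports of type $w$, they contain a matching that covers exactly these ports and the new vertices. The resulting hypergraph $\cT$ has $\tO(t)$ vertices and bounded maximum degree.

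If $W$ is admissible, then $\cT-\{s_w:w\in W\}$ has a perfect matching. Indeed, take $\psi$ from Claim~\ref{cl:signed}, and use $m(e)-\psi(e)$ of the $2m(e)$ edges created for each cell $e$. The number of ports of type $w$ that remain to be covered is
\[
\partial m(w)+\one_W(w)+\one_{X\setminus W}(w)=q(w),
\]
as required.

For each vertex $s$ of $\cT$, say of type $w$, choose a cell $f_s\ni w$ uniformly and independently, and put $\pi(s)=f_s\setminus\{w\}$. Consider the following bad events: a pair $\pi(s)$ meets $X$; two pairs $\pi(s),\pi(s')$ meet; the three cells chosen for an edge of $\cT$ do not form a good star. Their probabilities are at most $3t/n$, $2/n$ and, by Claim~\ref{cl:star}, $1/\log n$. Each event involves at most three of the random choices, and the events involving any one choice have total probability $o(1)$. By the general form of the Lov\'asz Local Lemma, we can avoid them all.

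For the star of each edge of $\cT$ in turn, choose a set $I$ as in the definition of a good star, avoiding $X$, all pairs $\pi(s)$ and all earlier sets $I$. This is possible since only $\tO(t)\le n^{1-\eps/2}$ vertices have to be avoided. Let $A$ be the union of all pairs $\pi(s)$ and all sets $I$.

Given an admissible $W$, fix a perfect matching of $\cT-\{s_w:w\in W\}$. For the stars $S$ of its edges take perfect matchings of $H[I\cup P(S)]$, and for the other stars take perfect matchings of $H[I]$. Together with the cells $f_{s_w}$ for $w\in W$, they form a perfect matching of $H[A\cup W]$.
\end{proof}

\medskip\noindent\textbf{Almost perfect matchings.}
The next two claims allow us to cover the vertices outside $A\cup X$ while controlling the sum of one function.

\begin{claim}\label{cl:frac}
Let $U$ have $u\le n/1000$ vertices in each part.
\begin{enumerate}[label=(\roman*)]
\item If $p^*$ is a fractional perfect matching of $H$ with $p^*\le n^{-1/2}$, then $H-U$ has a fractional perfect matching $p\le2n^{-1/2}$ with $\|p-p^*\|_1=O(u)$.
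\item There is a fractional perfect matching $p\le2/n$ of $H-U$ such that $|\langle p,v\rangle|=O(u^2/n)\|v\|_\infty$ for every $v\colon E\to\R$ with $\partial v=0$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $E'$ be the set of cells avoiding $U$. Let $r\colon V\setminus U\to\R$ have the same sum $n\bar r$ on each part, and extend it by zero. The function $e\mapsto(r(e)-2\bar r)/n$ on $E$ is mapped to $r$ by $\partial$. Let $\Phi r$ be its restriction to $E'$. A vertex outside $U$ lies in at most $2u$ cells that meet $U$. Hence $\partial\Phi r=r-Rr$, where $R$ is linear, $Rr$ again has equal sums on the parts, and $\|Rr\|_\infty\le10u\|r\|_\infty/n$. So $r'=\sum_{j\ge0}R^jr$ satisfies
\[
\partial\Phi r'=r\qquad\text{and}\qquad\|r'-r\|_\infty\le20u\|r\|_\infty/n.
\]

For (i), let $\alpha=110u/n$, let $p_0$ be the restriction of $(1-\alpha)p^*+\alpha/n$ to $E'$, and let $r=1-\partial p_0$ on $V\setminus U$. Then $0\le r\le1$ and $\bar r\le3u/n$. It follows that $-106u/n^2\le\Phi r'\le O(1/n)$ and $\|\Phi r'\|_1=O(u)$. Thus $p=p_0+\Phi r'$ is as required.

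For (ii), do the same with $p_0=1/n$ on $E'$. Now $\|r'\|_\infty\le3u/n$, so $0\le p\le2/n$. If $\partial v=0$, then $\sum_{e\in E}v(e)(1-|e\cap U|)=0$. As at most $3u^2$ cells have two or more vertices in $U$, this gives $|v(E')|=O(u^2)\|v\|_\infty$. Moreover, the sum of $v$ over the cells of $E'$ at any one vertex has absolute value at most $2u\|v\|_\infty$. Inserting these two estimates into $p(e)=(1+r'(e)-2\bar{r'})/n$ proves (ii).
\end{proof}

\begin{claim}\label{cl:nibble}
Let $U\supseteq X$ be as in Claim~\ref{cl:frac}, let $p\le2n^{-1/2}$ be a fractional perfect matching of $H-U$, and let $v\colon E\to\R$. Then there is a matching $M$ which covers $V\setminus U$, avoids $U\setminus X$, and satisfies $|v(M)-\langle p,v\rangle|\le o(t)\|v\|_\infty$.
\end{claim}

\begin{proof}
By scaling, assume that $\|v\|_\infty\in\{0,1\}$, and put $\omega_1=1$ and $\omega_2=2+v$. Keep each cell $e$ independently with probability $n^{1/3}p(e)$. By the Chernoff bound, with high probability all degrees are at most $\Delta=n^{1/3}+n^{1/4}$ and the total $\omega_i$-weight is $n^{1/3}\langle p,\omega_i\rangle\pm n$ for $i=1,2$. Theorem~\ref{thm:egj} gives a matching $M'$ in $H-U$ with $\omega_i(M')=\langle p,\omega_i\rangle+O(n^{1-1/2700})$. So both the number of uncovered vertices of $H-U$ and $|v(M')-\langle p,v\rangle|$ are $O(n^{1-1/2700})=o(t^2/n)$. By the choice of $X$, we can greedily cover these vertices with disjoint cells whose other two vertices lie in $X$.
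\end{proof}

\medskip\noindent\textbf{Approximate characters.}
An \emph{approximate character} of $H$ is a pair $(\chi,v)$ of functions $\chi\colon V\to\T$ and $v\colon E\to\R$ such that
\[
\partial v=0\qquad\text{and}\qquad\chi(e)\equiv v(e)/n\pmod1\quad\text{for all }e\in E.
\]
Its \emph{norm} is $\|v\|_\infty$. If $v=0$, we say that $\chi$ is \emph{exact}. The approximate characters form a group, on which the autotopisms act.

Summing over the cells at a vertex $w\in V_i$ gives $n\chi(w)=-\chi(V\setminus V_i)$. In particular, $n\chi$ is constant on each part. Adding this identity over the three vertices of a cell gives the first of the following two relations, and summing $\chi(e)$ over all cells gives the second:
\begin{equation}\label{eq:basic}
v(e)\equiv-2\chi(V)\pmod1\quad\text{for all }e\in E,\qquad\qquad n\chi(V)=0.
\end{equation}

\begin{claim}\label{cl:rank}
If $(\chi_1,v_1)$ and $(\chi_2,v_2)$ are approximate characters of norm at most $n^{1/100}$, then $v_1$ and $v_2$ are linearly dependent over $\R$.
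\end{claim}

\begin{proof}
First consider an approximate character $(\chi,v)$ with $0<\zeta:=\|v\|_\infty/n=o(1)$. Let $\mu_i$ be the mean of $\ee(\chi(w))$ over $w\in V_i$. We show that $|\mu_1|=O(\zeta^2)$.

For a uniformly random cell $e=\{x,y,z\}$, the row $x$ and the column $y$ are independent, and $v(e)$ has mean zero given $z$. Hence
\[
\mu_1\mu_2=\mathbb E\big[\ee(-\chi(z))\,\ee(v(e)/n)\big]=\overline{\mu_3}+O(\zeta^2),
\]
and the same holds with the parts permuted. So either all $|\mu_i|$ are $O(\zeta^2)$, or all are $1-O(\zeta^2)$.

In the second case there are $\alpha_i\in\T$ such that $\chi$ is within $1/100$ of $\alpha_i$ on at least nine tenths of $V_i$. Every vertex lies in a cell with two of these typical vertices. Therefore $\|\alpha_1+\alpha_2+\alpha_3\|\le1/25$, and $\chi$ is within $1/10$ of $\alpha_i$ on all of $V_i$. We can thus lift $\chi$ to a function $f\colon V\to\R$ with $|f(e)|<1/2$ for all cells, and then $f(e)=v(e)/n$. But now $\sum_ev(e)^2=n\sum_wf(w)\partial v(w)=0$, contrary to $\zeta>0$.

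Suppose that $v_1$ and $v_2$ are independent. For integers $1\le a,b\le n^{0.6}$ consider the unit vectors $n^{-1/2}\ee(a\chi_1+b\chi_2)$ in $\mathbb C^{V_1}$. There are $\ell=n^{1.2}$ of them. By what we have just shown, with $\zeta\le2n^{-0.39}$, their pairwise inner products are $O(n^{-0.78})$. Their Gram matrix has trace $\ell$ and rank at most $n$, so the squared moduli of its entries sum to at least $\ell^2/n$. Hence $\ell^2/n\le\ell+O(\ell^2n^{-1.56})$, a contradiction.
\end{proof}

Call an approximate character \emph{principal} if its norm is positive, at most $n^\eps$, and as small as possible subject to this. By~\eqref{eq:basic} all norms lie in $\frac1n\Z$. So a principal character exists as soon as some norm lies in $(0,n^\eps]$. Let $(\chi_0,v_0)$ be principal. By Claim~\ref{cl:rank} and division with remainder, every approximate character of norm at most $n^{1/100}$ is the sum of an integer multiple of $(\chi_0,v_0)$ and an exact character. In particular,
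\begin{equation}\label{eq:sign}
v_0\circ g=\pm v_0\qquad\text{for every autotopism }g.
\end{equation}

\begin{claim}\label{cl:criterion}
Suppose that $\chi(V)=0$ for every exact $\chi$. Then $H$ has a perfect matching in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item There is no principal character.
\item There is a principal character $(\chi_0,v_0)$ with $\chi_0(V)=0$.
\item There are a principal character $(\chi_0,v_0)$, a real number $\tau\equiv\chi_0(V)\pmod1$ and fractional perfect matchings $p^-,p^+\le n^{-1/2}$ of $H$ such that
\[
\langle p^-,v_0\rangle/n+n^{-2\eps}\le\tau\le\langle p^+,v_0\rangle/n-n^{-2\eps}.
\]
\end{enumerate}
\end{claim}

\begin{proof}
Let $t=n^{1-\eps}$ in case (a) and $t=n^{1-10\eps}$ otherwise, and take $X$ and $A$ as above. The empty set is admissible, so $H[A]$ has a perfect matching $M_A$. In cases (b) and (c) write $\Lambda=\|v_0\|_\infty$, and in case (b) put $\tau=0$. We first extend $M_A$ to a matching $M$ that covers $V\setminus X$ and, in cases (b) and (c), satisfies
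\begin{equation}\label{eq:target}
|v_0(M)-n\tau|\le t\Lambda.
\end{equation}

In case (a), apply Claim~\ref{cl:frac}(ii) and Claim~\ref{cl:nibble} with $U=A\cup X$.

In case (b), the function $v_0$ is integer-valued by~\eqref{eq:basic}, and it takes both signs. By~\eqref{eq:sign}, the autotopisms fixing $v_0$ form a subgroup of index at most $2$. The orbits of this subgroup on vertices have size at least $n/2$, so each vertex lies in at most a $2/n$ proportion of each of its orbits on cells. Hence any set of fewer than $n/2$ vertices is avoided by a cell with $v_0>0$ and by a cell with $v_0<0$. Start with $M_A$. As long as the sum of $v_0$ exceeds $\Lambda$ in absolute value, add a disjoint cell of the opposite sign that avoids $X$. After at most $|A|\Lambda$ steps we reach a matching $M_0$ with $|v_0(M_0)|\le\Lambda$. The set $U=V(M_0)\cup X$ has $u=\tO(n^{1-9\eps})$ vertices in each part, so $u^2/n=o(t)$. Claim~\ref{cl:frac}(ii) and Claim~\ref{cl:nibble} now give $M$.

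In case (c), let $U=A\cup X$ and apply Claim~\ref{cl:frac}(i) to $p^-$ and $p^+$. Both the resulting changes in $\langle p^\pm,v_0\rangle$ and $|v_0(M_A)|$ are $\tO(t\Lambda)=o(n^{1-2\eps})$. So a convex combination $p$ of the two new fractional matchings satisfies $v_0(M_A)+\langle p,v_0\rangle=n\tau$, and Claim~\ref{cl:nibble} gives $M$.

Let $W=V\setminus V(M)\subseteq X$. It remains to show that $W$ is admissible, for then we can replace $M_A$ with a perfect matching of $H[A\cup W]$. Note that every exact character has sum $0$ on $V$ and on $V(M)$, and hence on $W$.

Let $\chi\colon V\to\T$. We may assume that $|\chi|<1/(40t)$, as otherwise~\eqref{eq:adm} is trivial. Let $\delta(e)\in[-|\chi|,|\chi|]$ represent $\chi(e)$, and put
\[
f(w)=\frac{\partial\delta(w)}n-\frac{2\delta(E)}{3n^2},\qquad v(e)=n\big(\delta(e)-f(e)\big).
\]
Then $\|f\|_\infty\le\frac53|\chi|$ and $\partial v=0$. So $(\chi-f,v)$ is an approximate character of norm at most $6n|\chi|<n/t$, and $|f(W)|\le5t|\chi|$. In case (a) this character is exact, and~\eqref{eq:adm} follows. In the other cases it is the sum of $j(\chi_0,v_0)$ and an exact character, where $j$ is an integer with $|j|\Lambda\le6n|\chi|$. By~\eqref{eq:target} we have $\|\chi_0(W)\|=\|\tau-v_0(M)/n\|\le t\Lambda/n$. Therefore $\|\chi(W)\|\le5t|\chi|+6t|\chi|$, as required.
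\end{proof}

We next describe the exact characters. Fix a row $x_0$ and a column $y_0$. Let $\Gamma$ be the abelian group generated by $V$, subject to $x_0=y_0=0$ and $x+y+z=0$ for all cells $\{x,y,z\}$. Let $\varphi\colon V\to\Gamma$ be the natural map, and let $L_i$ be the multiset of its values on $V_i$. For every row $x$ we have $\varphi(x)+L_2=-L_3$. The row $x_0$ and the column $y_0$ give $L_1=L_2=-L_3$. So the elements of $L_1$ generate $\Gamma$, and translation by any of them fixes $L_2$. It follows that $\Gamma$ is finite, say of order $N$, and that $\varphi$ takes each value exactly $n/N$ times on each part.

Call the sets $\varphi^{-1}(\gamma)\cap V_i$ \emph{classes}. Three classes from different parts whose values sum to $0$ induce a Latin square of order $n/N$, which we call a \emph{block}. The exact characters are obtained by composing $\varphi$ with a homomorphism $\Gamma\to\T$ and adding, on the three parts, three constants with sum $0$. Thus two vertices of one part lie in the same class if and only if all exact characters agree on them. In particular, autotopisms permute the classes.

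\begin{proof}[Proof of Theorem~\ref{thm:even}]
An obstructed square has no transversal, so suppose that $H$ is not obstructed. The element $\varphi(V)=3(n/N)\sum_{\gamma\in\Gamma}\gamma$ can be non-zero only if $n/N$ is odd and $\Gamma$ has exactly one involution. In that case the Sylow $2$-subgroup of $\Gamma$ is cyclic, and projecting onto it shows that $H$ is obstructed. Hence $\varphi(V)=0$, and so $\chi(V)=0$ for every exact $\chi$.

By Claim~\ref{cl:criterion}(a) we may assume that there is a principal character $(\chi_0,v_0)$, say of norm $\Lambda$. By~\eqref{eq:sign} and transitivity on cells, $v_0$ takes only the values $\pm\Lambda$. As $\partial v_0=0$, each of them occurs on half of the cells at every vertex, and some autotopism $g$ satisfies $v_0\circ g=-v_0$. Then $\chi_0+\chi_0\circ g$ is exact, so $2\chi_0(V)=0$. By~\eqref{eq:basic}, $\Lambda$ is a positive integer. Now Claim~\ref{cl:criterion}(c) applies with $\tau\in\{0,1/2\}$ and with $p^\pm$ equal to $2/n$ on the cells where $v_0=\pm\Lambda$.
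\end{proof}

\medskip\noindent\textbf{Odd order.}
From now on let $n$ be odd. By~\eqref{eq:basic}, $\chi(V)$ has odd order for every approximate character, and $\chi(V)=0$ for every exact one. By Claim~\ref{cl:criterion} we may therefore assume that there is a principal character $(\chi,v)$ with
\[
D:=\chi(V)\ne0.
\]
Let $\Lambda\le n^\eps$ be its norm. If an autotopism $g$ satisfied $v\circ g=-v$, then $\chi+\chi\circ g$ would be exact, giving $2D=0$ and so $D=0$. Hence $v$ is invariant under all autotopisms. Consequently, $v$ has the same distribution on the cells at every vertex.

For every autotopism $g$, the character $\chi\circ g-\chi$ is exact and thus constant on each class. The stabiliser of a class $C$ is transitive on $C$, and it acts on the values of $\chi$ on $C$ by translations. So these values are uniformly distributed on a coset of a finite subgroup of $\T$. The order of this subgroup divides $n/N$. It is the same for all classes in one part $V_i$, since their values are translates of each other, and we denote it by $h_i$. Put
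\[
h=\operatorname{lcm}(h_1,h_2,h_3),\qquad K=n/h,\qquad\lambda=\frac1{n^2}\sum_{e\in E}\ee(v(e)/K).
\]
Then $K$ is an odd multiple of $N$. The function $h\chi$ is constant on each class, so $v$ is constant modulo $K$ on each block.

\begin{claim}\label{cl:structure}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item Either $\lambda=0$, or $|\lambda|^{-2}$ is an integer between $1$ and $N$.
\item $3\le K\le10\Lambda$.
\item $3ND=0$.
\end{enumerate}
\end{claim}

\begin{proof}
(i) Let $F_i(\gamma)$ be the value of $\ee(h\chi)$ on the class $\varphi^{-1}(\gamma)\cap V_i$. Averaging $\ee(v/K)$ over the cells of a row gives
\[
\frac1N\sum_{\gamma'\in\Gamma}F_2(\gamma')F_3(-\gamma-\gamma')=\lambda\overline{F_1(\gamma)}\qquad\text{for all }\gamma\in\Gamma.
\]
Expand $F_i=\sum_\xi a_i(\xi)\xi$ in the complex characters $\xi$ of $\Gamma$. Then $a_2a_3=\lambda\overline{a_1}$, and likewise with the indices permuted. If $\lambda\ne0$, it follows that $a_1,a_2,a_3$ have the same support and have modulus $|\lambda|$ on it. By Parseval's identity, this support has size $|\lambda|^{-2}$.

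(ii) If $K>10\Lambda$, then $|\lambda|^2\ge\cos^2(\pi/5)>1/2$, and so $|\lambda|=1$ by (i). Then $v$ is constant modulo $K$, hence constant, and hence zero. This is a contradiction.

Suppose next that $K=1$. Then $N=1$, so each part is a single class. Identify $\T$ with the circle $\R/n\Z$ by scaling, and fix a row $x$. For each cell $e=\{x,y,z\}$ draw the arc of signed length $v(e)$ from $-\chi(x)-\chi(z)$ to $\chi(y)$. With $k_i=n/h_i$, the arcs start at the points of a coset $c+k_3\Z$, each $k_3$ times, and they end at the points of a coset $b+k_2\Z$, each $k_2$ times. Let $J(s)$ be the signed number of arcs passing over a point $s$ outside these cosets. Its mean is zero because $\partial v(x)=0$. With $\sigma(s)=s-\lfloor s\rfloor-\frac12$ we therefore have
\[
J(s)=k_2\,\sigma\Big(\frac{s-b}{k_2}\Big)-k_3\,\sigma\Big(\frac{s-c}{k_3}\Big),
\]
as both sides are step functions with the same jumps and the same mean. Since $k_2$ and $k_3$ are odd, the right-hand side is congruent to $c-b$ modulo $1$. So $b-c$ is an integer, and hence so is $v(e)$ for every cell $e\ni x$. By~\eqref{eq:basic} this gives $2D=0$, a contradiction. As $K$ is odd, we get $K\ge3$.

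(iii) The elements of a subgroup of odd order sum to zero. Hence $\chi(C)=(n/N)\chi(w)$ for every class $C$ and every $w\in C$. Recall that $n\chi$ takes a constant value $\kappa_i$ on $V_i$. So $N\chi(C)=\kappa_i$ for each of the $N$ classes $C\subseteq V_i$, and thus $ND=N(\kappa_1+\kappa_2+\kappa_3)$. By~\eqref{eq:basic} we have $\kappa_1+\kappa_2+\kappa_3=-2D$.
\end{proof}

Call a value of $v$ \emph{popular} if it is taken on at least $n^{3/2}$ cells. We say that a transitive Latin square of odd order is \emph{critical} if it has a principal character whose popular values are exactly $2/3$ and $-1/3$. By~\eqref{eq:basic}, such a character has $D\ne0$, so the preceding discussion applies to it.

\begin{claim}\label{cl:noncritical}
If $H$ is not critical, then it has a perfect matching.
\end{claim}

\begin{proof}
Let $\theta\in(0,1)$ represent $-2D$. All values of $v$ lie in $\theta+\Z$, so there are at most $2\Lambda+1$ of them. Thus only $O(n^{3/2+\eps})$ cells have an unpopular value, and they contribute $O(n^{3/2+2\eps})$ to the sum $v(E)=0$. By Claim~\ref{cl:structure}, all values of $v$ and all real numbers $\tau\equiv D$ are multiples of $1/(3N)$, and $1/(3N)\ge n^{-\eps}/30$. As $v$ never vanishes, there are popular values of both signs.

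Let $a^-\le\theta-1$ and $a^+\ge\theta$ be the smallest and the largest popular value. The cells with any given popular value form a regular hypergraph of degree at least $n^{1/2}$. Uniform weights on these cells give fractional perfect matchings $p^\pm\le n^{-1/2}$ with $\langle p^\pm,v\rangle=na^\pm$. If some $\tau\equiv D$ lies strictly between $a^-$ and $a^+$, then Claim~\ref{cl:criterion}(c) applies. Otherwise $a^-=\theta-1$, $a^+=\theta$ and $\theta\equiv D$. Then $3D=0$, so $\theta\in\{1/3,2/3\}$, and one of $\pm(\chi,v)$ shows that $H$ is critical.
\end{proof}

\begin{claim}\label{cl:critical}
If $H$ is critical, then $V$ can be partitioned into the vertex sets of three blocks, each of which is a transitive Latin square of order $n/3$ that is not critical.
\end{claim}

\begin{proof}
Let $(\chi,v)$ be as in the definition of a critical square. Since $v(E)=0$, the values $2/3$ and $-1/3$ are taken on proportions $1/3+o(1)$ and $2/3+o(1)$ of the cells. Hence
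\[
|\lambda|^2=\frac{5+4\cos(2\pi/K)}9+o(1).
\]
As $K\ge3$, the two values are different modulo $K$, so $0<|\lambda|<1$. By Claim~\ref{cl:structure}(i) we get $|\lambda|^2\le1/2$, which excludes $K\ge5$. Thus $K=3$ and $|\lambda|^{-2}=3\le N$. Since $N$ divides $K$, we have shown that
\begin{equation}\label{eq:three}
N=K=3\quad\text{in every sufficiently large critical square.}
\end{equation}

Now $v$ is constant modulo $3$ on each block. Every vertex lies in three blocks, each containing a third of its cells. So it lies in exactly one block on which $v\equiv2/3\pmod3$. There are three such blocks, their vertex sets partition $V$, and the autotopisms permute them. Let $H'$ be one of them. An autotopism that maps a vertex of $H'$ into $H'$ fixes $H'$, so $H'$ is transitive.

In particular, $v$ has the same mean $a$ on the cells of $H'$ at each vertex of $H'$. Restrict $\chi$ to $H'$ and subtract $a/n$ on the rows. This gives an approximate character $(\chi',v')$ of $H'$ with $v'=(v-a)/3$. Its norm is at most $\Lambda\le(n/3)^{1/100}$, and $v'$ is constant on all but $o(n^2)$ cells of $H'$.

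Suppose that $H'$ is critical. By Claim~\ref{cl:rank}, applied to $H'$, the function $v'$ is then a multiple of a function that takes two different values, each on at least a quarter of the cells. So $v'=0$ and $\chi'$ is exact. By~\eqref{eq:three}, each part of $H'$ consists of three classes of $H'$, and thus $\chi$ takes at most three values on it. But the parts of $H'$ are classes of $H$, so $h_1,h_2,h_3\le3$. This contradicts $h=n/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Claims~\ref{cl:criterion} and~\ref{cl:noncritical}, every sufficiently large transitive Latin square of odd order that is not critical has a transversal. If $H$ is critical, we apply this to the three blocks from Claim~\ref{cl:critical} and take the union of their transversals.
\end{proof}

\section{Open problems and concluding remarks}

We have proved Conjecture~\ref{conj:ryser} for large transitive Latin squares. The proof depends on symmetry in two ways. First, Claim~\ref{cl:star} holds for every cell because the orbit of a cell is spread evenly over the vertices. Without symmetry the same argument covers only most cells, and the remaining ones might be exactly those that a transversal has to use. Second, in the main case the level sets of $v$ are regular, which makes it easy to see which sums fractional perfect matchings can attain. A proof of the full conjecture along these lines would need a substitute for both facts.

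We do not know whether Theorem~\ref{thm:even} holds for all large transitive Latin squares of even order. A case that our method does not reach is that of a principal character with $\chi(V)=1/2$ whose function $v$ is bounded and vanishes on all but $O(n)$ cells. A transversal then has to contain linearly many of the other cells.

Finally, our absorber relies on the fact that any two vertices from different parts determine a cell. In the conjecture of Aharoni and Berger the matchings may be repeated many times, so the underlying graph can be sparse. A natural symmetric test case is the following question. Given elements $g_1,\dots,g_{n-1}$, not necessarily distinct, of a group of order $n$, are there always distinct elements $x_1,\dots,x_{n-1}$ such that the products $g_ix_i$ are distinct? For abelian groups this is a theorem of Hall~\cite{hall}.

\end{document}
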